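# Phantom automorphisms and fake little discs operads

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge5$, the space of homotopy automorphisms of the little $n$-discs operad $E_n$ has an uncountable homotopy group. This answers a question of Kupers. For $n\ge 3$, the operad $E_n$ is determined by its arity truncations if and only if $n\not\equiv3\pmod 4$. When $n\equiv 3\pmod 4$, there are continuum many inequivalent operads with the same truncations. Both results come from a congruence in operadic Quillen cohomology. We also prove that the chain operad of $E_n$ is rigid in positive characteristic.

## 1. Introduction

Hoang [Ho1, Ho2] and Harpaz–Hoang [HH] developed the Quillen and Hochschild cohomology of operads, with $E_n$ as the main example. These theories govern the automorphisms and deformations of $E_n$. Rationally, both are described by graph homology. We show that the integral answers are of a different kind.

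All mapping spaces are derived. Write $\tau_r$ for truncation to arities $\le r$, and put $A_r=\operatorname{Aut}(\tau_rE_n)$, so that $\operatorname{Aut}(E_n)=\operatorname{holim}_r A_r$.

### Previous results

Horel [Hor] proved that $\operatorname{Aut}(E_2)\simeq O(2)$, and Fiedorowicz [Fi] gave a recognition principle for $E_2$. For $n\geq 3$, Fresse–Willwacher [FW1] gave a rational recognition principle.

Building on Willwacher [Wi], Fresse–Turchin–Willwacher [FTW] and Fresse–Willwacher [FW2] expressed $\operatorname{Aut}(E_n^{\mathbb Q})$ through graph homology. For $n\ge3$ and $1\le j\le 2n-4$, their result is

$$
\pi_j\operatorname{Aut}(E_n^{\mathbb Q})=\begin{cases}\mathbb Q& j=n-k,\quad k\ge1,\quad k\equiv 2n+1 \pmod 4,\\ 0&\text{otherwise.}\end{cases}\tag{1.1}
$$

The generator is the $k$-gon graph. For $j=0$, the same formula gives the kernel of the surjection $\pi_0\operatorname{Aut}(E_n^{\mathbb Q})\to\mathbb Q^\times$.

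Integrally, every endomorphism of $E_n$ is invertible [HKK]. Krannich–Kupers [KK] proved a dichotomy: either the higher homotopy groups of $\operatorname{Aut}(E_n)$ agree rationally with those of $\operatorname{Aut}(E_n^{\mathbb Q})$, or some homotopy group is uncountable. Kupers [Ku, Question 4.7] asks whether uncountable groups occur, and relates this to whether the towers $(\pi_jA_r)_r$ are Mittag-Leffler.

### New results

**Theorem A.** *Let $n\ge3$ and $0\le j\le 2n-4$. The tower $(\pi_jA_r)_r$ fails to be Mittag-Leffler if and only if*
$$j\le n-3\quad\text{and}\quad n+j\equiv3\pmod 4.$$
*In that case $\lim^1_r\pi_jA_r$ has cardinality $2^{\aleph_0}$, and no nonzero element of the group $\mathbb Q$ in (1.1) comes from $\pi_j\operatorname{Aut}(E_n)$.*

Call a class in $\pi_i\operatorname{Aut}(E_n)$ *phantom* if it is trivial in every $\pi_iA_r$.

**Corollary B.** *If $0\le i\le n-4$ and $n+i\equiv2\pmod4$, then $\pi_i\operatorname{Aut}(E_n)$ contains $2^{\aleph_0}$ phantom classes. Such an $i$ exists for every $n\ge5$. In particular, $E_6,E_{10},E_{14},\dots$ have uncountably many homotopy classes of automorphisms.*

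**Corollary C.** *Let $n\ge3$. Up to weak equivalence, the number of topological operads $P$ with $\tau_rP\simeq\tau_rE_n$ for all $r$ is $2^{\aleph_0}$ if $n\equiv3\pmod4$, and is $1$ otherwise. All these operads are rationally equivalent to $E_n$.*

Thus $E_3$ cannot be characterised by homotopy-invariant conditions that each involve finitely many arities, even if its rational homotopy type is also prescribed.

Our last result concerns the Hochschild and Quillen cohomology groups $\mathrm{HH}^*$ and $\mathrm{HQ}^*$ of [Ho2, HH].

**Theorem D.** *Let $n\ge1$ and let $\mathbb F$ be a field of characteristic $p>0$. Let $E_n\to Q$ be a map of simplicial operads, with $Q(0)$ contractible and all $H_i(Q(s);\mathbb F_p)$ finite. Then*
$$\mathrm{HH}^i(E_n;C_*(Q;\mathbb F))=0\ \ (i>0),\qquad \mathrm{HQ}^i(E_n;C_*(Q;\mathbb F))=0\ \ (i\ge -n).$$
*Consequently:*

1. *Every deformation of $C_*(E_n;\mathbb F)$ over an Artinian local ring with residue field $\mathbb F$ is trivial.*
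2. *If $O$ is an operad in connective spectra and $\mathbb Z\otimes O\simeq C_*(E_n;\mathbb Z)$ as operads in $\mathbb Z$-modules, then $O\simeq\Sigma^\infty_+E_n$.*

In characteristic zero, by contrast, the degree-zero derivations of the chains on $E_2$ already contain the Grothendieck–Teichmüller Lie algebra [Wi].

To prove Theorem A, we extract a homomorphism $c\colon\pi_jA_r\to\mathbb Q$ from the $k$-gon, where $k=n-j$ (on a subgroup of index two if $j=0$). It is nonzero for every $r$. However, a fixed multiple of it takes values in $\mathbb Z[1/k!]$ that are divisible by every prime $p$ with $k<p\le r$.

We do not decide whether $\operatorname{Aut}(E_3)$ or $\operatorname{Aut}(E_4)$ has an uncountable homotopy group.

## 2. The finite stages

In §§2–6 we fix $n\ge3$ and write $E=E_n$. Operads in spaces have contractible spaces of nullary and unary operations. As in [GW, KK], we model them by Segal presheaves on closed trees, and $\tau_r$ is restriction to trees whose vertices have at most $r$ inputs.

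These subcategories exhaust the category of trees. So the $\infty$-category of operads is the limit of the $\infty$-categories of truncated operads. In particular, the operads in Corollary C are classified by $\pi_0\operatorname{holim}BA_r$, as in Wilkerson's classification of spaces with the same Postnikov sections [Wk]. By [BK, IX.3], we have a bijection and an exact sequence

$$
\pi_0\operatorname{holim}BA_r={\lim}^1\pi_0A_r,\qquad
1\to{\lim}^1\pi_{i+1}A_r\to\pi_i\operatorname{Aut}(E)\to\lim\pi_iA_r\to1. \tag{2.1}
$$

Put $A_r^{\mathbb Q}=\operatorname{Aut}(\tau_rE^{\mathbb Q})$. Let $U_r\subset\pi_0A_r$ and $U_r^{\mathbb Q}\subset\pi_0A_r^{\mathbb Q}$ be the subgroups acting trivially on $\pi_{n-1}$ in arity two. Call a group *unipotent* if it is nilpotent, uniquely divisible and of finite rank.

**Lemma 2.1.**

(a) *For $j\ge1$, the group $\pi_jA_r$ is finitely generated and $\pi_jA_r\otimes\mathbb Q\cong\pi_jA_r^{\mathbb Q}$.*

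(b) *The group $U_r$ is countable and $U_r^{\mathbb Q}$ is unipotent. The map $U_r\to U_r^{\mathbb Q}$ has finite kernel, and every element of $U_r^{\mathbb Q}$ has a positive power in its image.*

*Proof.* Part (a) is also in [KK]. We use Sullivan's Postnikov induction [Su].

Put $X=E(r)$. By [GW, Theorem 3.2.7],
$$A_r\simeq A_{r-1}\times_{\operatorname{Aut}(\partial\to M)}\operatorname{Aut}(\partial\to X\to M),\tag{2.2}$$
where the automorphisms are those of diagrams of $\Sigma_r$-spaces. The pair $(X,\partial)$ is equivalent to the Fulton–MacPherson manifold with its boundary, a finite free $\Sigma_r$-CW pair. The space $\partial$ is a finite homotopy colimit of products of spaces $E(s)$ with $s<r$. The space $M$ is the homotopy limit of the $E(S)$ over proper subsets $S\subset\{1,\dots,r\}$.

Let $F_r$ be the fibre of $X\to M$. By the Fadell–Neuwirth fibrations, it is the total fibre of the split cube $T\mapsto\bigvee_TS^{n-1}$, for $T\subseteq\{1,\dots,r-1\}$. So $F_r$ is simply connected and of finite type, and $\pi_*F_r$ injects into $\pi_*X$. The space $M$ is an iterated fibration with fibres $F_s$, $2\le s<r$. The same description applies to $E^{\mathbb Q}$, with $X,M,F_r$ rationalised and $\partial$ replaced by a space with the same rational homology.

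Let $X\to X_q\to M$ be the Moore–Postnikov factorisation in which $X_q\to M$ has as fibre the $q$-th Postnikov section of $F_r$. Define $A_{r,q}$ by replacing $X$ with $X_q$ in (2.2). Then $A_{r,1}=A_{r-1}$. Since $(X,\partial)$ is finite-dimensional and $X$ is simply connected, obstruction theory shows that $\pi_jA_r\cong\pi_jA_{r,q}$ for large $q$. The same holds rationally. We may therefore prove the lemma for the $A_{r,q}$ by induction, starting from $A_1=*$.

Put $\pi=\pi_qF_r$ and $H^i=H^i_{\Sigma_r}(X_{q-1},\partial;\pi)$. This group is finitely generated, and its analogue for $E^{\mathbb Q}$ is $H^i\otimes\mathbb Q$. By the classification of $K(\pi,q)$-fibrations, the fibre of
$$A_{r,q}\to A_{r,q-1}\times\operatorname{Aut}_{\Sigma_r}(\pi)$$
has $j$-th homotopy group $H^{q-j}$. The image on $\pi_0$ is the stabiliser of the relative $k$-invariant $\kappa\in H^{q+1}$. Part (a) follows from the five lemma.

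For (b), define $U_{r,q}$ and $U^{\mathbb Q}_{r,q}$ like $U_r$ and $U_r^{\mathbb Q}$. The rational homotopy of $E(s)$ is generated under Whitehead products by $\pi_{n-1}$, which is detected in arity two. So these groups act trivially on the rational homotopy of all the fibres introduced so far. It follows that they act unipotently on the rational homology of $X_{q-1}$ and $\partial$, hence on $H^i\otimes\mathbb Q$. Also, $U_{r,q}$ acts on $\pi$ through a finite group.

Thus $U^{\mathbb Q}_{r,q}$ is an extension of the stabiliser of $\kappa$ in $U^{\mathbb Q}_{r,q-1}$ by a quotient vector space of $H^q\otimes\mathbb Q$, with unipotent action. The stabiliser is closed under taking roots. Hence $U^{\mathbb Q}_{r,q}$ is unipotent. Countability of $U_{r,q}$ is clear.

By induction, the kernel of $U_{r,q}\to U^{\mathbb Q}_{r,q}$ has a finite-index subgroup contained in $\operatorname{coker}(\pi_1A_{r,q-1}\to H^q)$. By (a) this subgroup is torsion, so it is finite.

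Finally, let $g\in U^{\mathbb Q}_{r,q}$. A power of its image in $U^{\mathbb Q}_{r,q-1}$ comes from some $h\in U_{r,q-1}$. This $h$ fixes $\kappa$ modulo torsion, so a power of $h$ fixes $\kappa$ and lifts to $U_{r,q}$. Hence a power of $g$ is the product of an element coming from $U_{r,q}$ and one coming from $H^q\otimes\mathbb Q$. Both have powers in the image of $U_{r,q}$. In a nilpotent group, the elements with a positive power in a given subgroup form a subgroup. This proves (b). ∎

## 3. The polygon invariant

Fix an odd $k$ with $3\le k\le n$. Put $j=n-k$, and let $r\ge k$. The construction below is an integral form of the passage from derivations of $E_n$ to graph cocycles in [Wi].

### 3.1 Fixing arity two

For a $\Sigma_2$-space $Y$, let $K_Y(S)$ be the space of equivariant maps from ordered pairs of distinct elements of $S$ to $Y$. These spaces form an operad. The composite of $x\in K_Y(S/T)$ and $y\in K_Y(T)$ sends $(a,b)$ to $y(a,b)$ if $a,b\in T$, and to $x(\bar a,\bar b)$ otherwise. A map $P\to K_Y$ is the same as an equivariant map $P(2)\to Y$.

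We treat two cases together, writing $K=K_Y$.

- *Integral case.* Here $Y=S^{n-1}$ and $R=\mathbb Z[1/k!]$. Let $G_r$ be the automorphism space of $\tau_rE$ over $\tau_rK$. It is the fibre of $A_r\to A_2$.
- *Rational case.* Here $Y=K(\mathbb Q,n-1)$ is the first Postnikov section of $S^{n-1}_{\mathbb Q}$, and $R=\mathbb Q$. Let $G_r^{\mathbb Q}$ be the automorphism space of $\tau_rE^{\mathbb Q}$ over $\tau_rK$.

We use the integral notation for both. The ring $H^*(K(S);R)$ is generated by classes $\omega_{ab}=(-1)^n\omega_{ba}$ of degree $n-1$. We regard its monomials as directed graphs on $S$.

### 3.2 A class in the Quillen cohomology of the Lie operad

We use dg operads over $R$ in arities $1,\dots,r$, equal to $R$ in arity one. Let $\Lambda$ be $R$ placed in degree $n-1$. Define the shifted chain operad of $P$ by
$$\mathcal CP(S)=C_*(P(S);R)\otimes\operatorname{Hom}(\Lambda^{\otimes S},\Lambda).$$
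By Cohen [Co], the homology of $\mathcal CE$ lies in degrees $\le0$, and $H_0\mathcal CE=\mathrm{Lie}$. The homology of $\mathcal CK$ lies in degrees divisible by $n-1$. Put $\mathsf G_g=H_{g(n-1)}\mathcal CK$. Then $\mathsf G_g(S)$ pairs with graphs on $S$ having $|S|-1+g$ edges.

Since $\tau_{\ge0}\mathcal CE\simeq\mathrm{Lie}$, the space $\operatorname{Map}(\mathrm{Lie},\mathcal CE)$ is discrete and has a canonical point. This point is fixed by $G_r$, because $\mathrm{Lie}$ is generated in arity two. So the universal family over $BG_r$ extends to a family of diagrams
$$\mathrm{Lie}\to\mathcal CE_b\to\mathcal CK,\qquad b\in BG_r.\tag{3.1}$$
Composition gives a map $\Phi\colon BG_r\to\operatorname{Map}(\mathrm{Lie},\mathcal CK)$. Let $\mu$ be the image of the base point.

Choose a non-negatively graded cofibrant resolution $L\to\mathrm{Lie}$, quasi-free on a complex $V$ of projective $\Sigma$-modules. Put $\mathsf T=\tau_{\le n-1}\tau_{\ge0}\mathcal CK$, using good truncations. There is a map
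$$\operatorname{Map}(L,\mathcal CK)\simeq\operatorname{Map}(L,\tau_{\ge0}\mathcal CK)\to\operatorname{Map}(L,\mathsf T).$$

The top-degree cycles of $\mathsf T$ form a square-zero ideal $\mathsf G_1[n-1]$, on which $\mathsf T$ acts through $\mathsf G_0$. So $(x,y)\mapsto\mu(x)+y$ is an operad map
$$L\ltimes\mathsf G_1[n-1]\to\mathsf T.\tag{3.2}$$
It exhibits its source as the homotopy pullback $\mathrm{Lie}\times_{\mathsf G_0}\mathsf T$. Mapping spaces from $L$ to $\mathrm{Lie}$ and to $\mathsf G_0$ are discrete. Hence, for $i\ge1$,
$$\pi_i(\operatorname{Map}(L,\mathsf T),\mu)\cong H^{n-1-i}\operatorname{Der}(L,\mathsf G_1).$$
Here $\operatorname{Der}^d$ consists of the derivations that lower degree by $d$. Taking $i=j+1$, we obtain a homomorphism
$$\Phi_*\colon\pi_jG_r\to H^{k-2}\operatorname{Der}(L,\mathsf G_1).\tag{3.3}$$

### 3.3 Evaluation on polygons

For $|S|\ge2$, let $\mathrm{Cyc}(S)$ be the free $R$-module on the cyclic orderings of $S$, viewed as cyclic words. It is an infinitesimal $\mathrm{Lie}$-bimodule. The right action is substitution through $\mathrm{Lie}\subset\mathrm{Ass}$, and operations of arity $\ge2$ act on the left by zero.

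A linear ordering of $S$ determines a directed path, and a cyclic ordering determines a directed polygon. Pairing with these graphs defines maps
$$\mathsf G_0\to\mathrm{Ass},\qquad \mathsf G_1\to\mathrm{Cyc}.$$

We fix signs as follows. Pairing with a directed graph gives an element of $\operatorname{Hom}(\Lambda^{\otimes S},\Lambda\otimes\Lambda^{\otimes\text{edges}})$. Match each vertex with the edge leaving it, and match the last vertex of a path with the output factor $\Lambda$. This identifies the Hom module with $R$ for a path and with $\Lambda$ for a polygon. The identifications commute with relabelling.

**Lemma 3.1.** *The map $\mathsf G_1\to\mathrm{Cyc}$ is a map of infinitesimal $\mathrm{Lie}$-bimodules.*

*Proof.* Under $K(S/T)\times K(T)\to K(S)$, a graph $\Gamma$ pulls back to $\Gamma/T\otimes\Gamma|_T$. Suppose that $\Gamma$ is a path or polygon and that $T$ is a proper nonempty subset. Then $\Gamma|_T$ has at most $|T|-1$ edges, with equality exactly when $T$ is an interval.

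So $\Gamma$ vanishes on $x\circ y$ for $y\in\mathsf G_1(T)$. For $y\in\mathsf G_0(T)$ it vanishes unless $T$ is an interval, and then its value is the product of the values of $\Gamma/T$ on $x$ and $\Gamma|_T$ on $y$. No sign occurs, because the matchings for $\Gamma/T$ and $\Gamma|_T$ compose to the matching for $\Gamma$.

Thus $\mathsf G_0\to\mathrm{Ass}$ is an operad map, and $\mathsf G_1\to\mathrm{Cyc}$ is compatible with it. The bracket is antisymmetric, so with a suitable choice of its sign it maps to $x_1x_2-x_2x_1$. ∎

Let $L_\infty\to\mathrm{Lie}$ be the minimal resolution, with antisymmetric generators $\ell_s$ of arity $s$ and degree $s-2$. It is a quasi-isomorphism over any ring [Fr]. Choose a lift $L\to L_\infty$. Define a derivation $\delta\colon L_\infty\to\mathrm{Cyc}$ by
$$\delta(\ell_k)=\sum_{\sigma\in\Sigma_k/C_k}\operatorname{sgn}(\sigma)\,(x_{\sigma1}\cdots x_{\sigma k}),\qquad\delta(\ell_s)=0\quad(s\ne k).$$

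**Lemma 3.2.** *$H^{k-2}\operatorname{Der}(L,\mathrm{Cyc})$ is free of rank one over $R$, generated by $\delta$.*

*Proof.* The module $\operatorname{Hom}_{\Sigma_s}(R\ell_s,\mathrm{Cyc}(s))=\operatorname{Hom}_{C_s}(\operatorname{sgn},R)$ is $R$ for odd $s$ and zero for even $s$. So $\operatorname{Der}(L_\infty,\mathrm{Cyc})$ has zero differential, and in degree $k-2$ it is $R\delta$.

Induction on arity shows that $V(s)\to R\ell_s$ is a quasi-isomorphism, hence a projective resolution. Filter $\operatorname{Der}(L_\infty,\mathrm{Cyc})\to\operatorname{Der}(L,\mathrm{Cyc})$ by arity. In arity $s$ it becomes the map from $\Sigma_s$-invariants to derived invariants, shifted into degree $s-2$. This is a quasi-isomorphism for $s\le k$, since $k!$ is invertible. For $s>k$, its cone has cohomology only in degrees $\ge s-1\ge k$. So the map is an isomorphism on $H^{k-2}$. ∎

Composing (3.3) with $\mathsf G_1\to\mathrm{Cyc}$ and taking the coefficient of $\delta$ defines homomorphisms
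$$c\colon\pi_jG_r\to\mathbb Z[1/k!],\qquad c\colon\pi_jG_r^{\mathbb Q}\to\mathbb Q.$$
By naturality, they are compatible with truncation in $r$ and with $G_r\to G_r^{\mathbb Q}$.

## 4. The congruence

Let $p>k$ be prime, and label the inputs in arity $p$ by $\mathbb Z/p$. Let $\mathrm{ev}\colon\mathrm{Cyc}(p)\to\mathbb F_p$ be the coefficient of $(x_0x_1\cdots x_{p-1})$. Then $\mathrm{ev}\circ\delta\colon L_\infty(p)\to\mathbb F_p[k-2]$ is a $C_p$-equivariant chain map.

**Lemma 4.1.** *Its class in $\operatorname{Ext}^{k-2}_{C_p}(\mathrm{Lie}(p),\mathbb F_p)$ is nonzero.*

*Proof.* We work over $\mathbb F_p$. Let $W=\mathbb F_p[C_p]$, with basis $e_0,\dots,e_{p-1}$ and augmentation ideal $I$. Give $\bigwedge W$ the exact differential
$$\partial(e_{i_1}\wedge\dots\wedge e_{i_s})=\sum_a(-1)^ae_{i_1}\wedge\dots\widehat{e_{i_a}}\dots\wedge e_{i_s}.$$
The modules $D_i=\bigwedge^{i+2}W$, for $i\ge0$, form a resolution of $I$. For $0<s<p$ the module $\bigwedge^sW$ is free, since $C_p$ acts freely on the $s$-element subsets of $\mathbb Z/p$.

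*Step 1: factoring through $D$.* Consider the Chevalley–Eilenberg complex of the free Lie algebra, with differential
$$\partial(w_1\wedge\dots\wedge w_s)=\sum_{a<b}(-1)^{a+b-1}[w_a,w_b]\wedge w_1\wedge\dots\widehat{w_a}\dots\widehat{w_b}\dots\wedge w_s.$$
There is a chain map $\theta$ from $L_\infty(p)$ to the multilinear part of $\bigwedge^{\ge2}$, shifted down by two. It sends $\ell_s(y_1,\dots,y_s)$ to $\pm\bar y_1\wedge\dots\wedge\bar y_s$. Here $\bar y$ is the image of $y$ in $\mathrm{Lie}$, and the sign depends only on $s$. It is a chain map because the only terms of $d\ell_s$ that survive are those with inner operation $\ell_2$.

Now include the free Lie algebra in the free associative algebra. Call a word $x_ix_{i+1}\cdots x_{i+t}$, with indices mod $p$, a *run starting at $i$*. For words $w_1,\dots,w_s$ that together use each letter once, put
$$\psi(w_1\wedge\dots\wedge w_s)=e_{i_1}\wedge\dots\wedge e_{i_s}$$
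if each $w_a$ is a run starting at $i_a$, and zero otherwise. This is a component of the Loday–Quillen map to the cyclic complex.

To check that $\psi$ is a chain map, note that each run $w_a$ has exactly one predecessor around the circle. Merging it into that predecessor contributes $(-1)^a$ times the wedge with $e_{i_a}$ omitted. If some word is not a run, both sides vanish.

Define $\varphi\colon\bigwedge^kW\to\mathbb F_p$ to be $1$ on $e_{i_1}\wedge\dots\wedge e_{i_k}$ whenever $0\le i_1<\dots<i_k<p$. Since $k$ is odd, $\varphi$ is an invariant cocycle. The left action on $\mathrm{Cyc}$ is zero, so
$$\delta(\ell_s(y_1,\dots,y_s))=\delta(\ell_s)(\bar y_1,\dots,\bar y_s).$$
It follows that $\mathrm{ev}\circ\delta=\pm\varphi\psi\theta$. Up to sign, our class is therefore the pullback of $[\varphi]\in\operatorname{Ext}^{k-2}_{C_p}(I,\mathbb F_p)$ along $\psi\colon\mathrm{Lie}(p)\to I\subset W$.

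*Step 2: $[\varphi]\ne0$.* The resolution $D$ is free in the relevant degrees. So if $[\varphi]=0$, then $\varphi=\beta\partial$ for an invariant functional $\beta$ on $\bigwedge^{k-1}W$. Write $k=2m+1$, and put
$$z=\frac1{m!}\Big(\sum_{i\in\mathbb Z/p}e_i\wedge e_{i+1}\Big)^m.$$
This is an invariant cycle. An invariant element of a free module is a norm, so $\beta(z)=0$. Hence $\varphi(e_0\wedge z)=-\beta(z)=0$.

On the other hand, $\varphi(e_0\wedge z)$ counts the sets of $m$ disjoint edges in the path $1,2,\dots,p-1$. Their number is $\binom{p-1-m}{m}$, which is prime to $p$ because $2m<p$. This is a contradiction.

*Step 3: the pullback is nonzero.* By Jacobson's formula, $(\sum x_i)^p-\sum x_i^p$ is a Lie polynomial in characteristic $p$. Its multilinear part $\sum_\sigma x_{\sigma0}\cdots x_{\sigma(p-1)}$ is an invariant element of $\mathrm{Lie}(p)$, and $\psi$ sends it to $\sum e_i$. It therefore suffices to show that the map $\mathbb F_p\to I$, $1\mapsto\sum e_i$, induces an isomorphism on $\operatorname{Ext}^{k-2}_{C_p}(-,\mathbb F_p)$.

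Write $W=\mathbb F_p[u]/u^p$, so that $\sum e_i=u^{p-1}$. The minimal resolution of $\mathbb F_p$ has differentials $u,u^{p-1},u,\dots$, and that of $I$ has differentials $u^{p-1},u,u^{p-1},\dots$. Our map lifts to multiplication by $u^{p-2}$ in even degrees and to the identity in odd degrees. Since $k-2$ is odd, the claim follows. ∎

**Proposition 4.2.** *If $p$ is prime and $k<p\le r$, then $c(\pi_jG_r)\subset p\,\mathbb Z[1/k!]$.*

The proof uses the finite dimension of $E(p)/C_p$, an idea also used in [HKK].

*Proof.* The map $K(\mathbb Z/p)\to Y^p$, $x\mapsto(x(i,i+1))_i$, is $C_p$-equivariant. Compose it with $C_*(Y^p)\simeq C_*(Y)^{\otimes p}\to\Lambda^{\otimes p}$ and reduce mod $p$. This gives a map
$$\widetilde{\mathrm{ev}}\colon\mathcal CK(p)\to\mathbb F_p[n-1]$$
in the derived $\infty$-category of $C_p$-modules. On $\mathsf G_1(p)$ it induces $\mathrm{ev}$. Restricting $\Phi$ to arity $p$ and composing with $\widetilde{\mathrm{ev}}$ gives
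$$\Psi\colon BG_r\to\operatorname{Map}_{C_p}(\mathrm{Lie}(p),\mathbb F_p[n-1]).$$

Let $\alpha\colon S^{j+1}\to BG_r$ be a based map. We compute $\Psi_*\alpha\in\operatorname{Ext}^{k-2}_{C_p}(\mathrm{Lie}(p),\mathbb F_p)$ in two ways.

First, the restriction of $\widetilde{\mathrm{ev}}$ to the connective cover factors through $\mathsf T(p)$, because its target is $(n-1)$-truncated. On the summand $\mathsf G_1(p)[n-1]$ in (3.2), it is $\mathrm{ev}$. Restriction to arity $p$ sends a derivation to its underlying chain map. Hence
$$\Psi_*\alpha=\pm c(\alpha)\,[\mathrm{ev}\circ\delta].$$

Second, by (3.1), $\Psi\alpha$ is a family of composites
$$\mathrm{Lie}(p)\to\mathcal CE_b(p)\to\mathbb F_p[n-1],\qquad b\in S^{j+1}.$$
The second maps form a section of a fibration over $S^{j+1}$ whose fibre has homotopy groups
$$\pi_i\operatorname{Map}_{C_p}(\mathcal CE(p),\mathbb F_p[n-1])=H^{p(n-1)-i}(E(p)/C_p;\mathbb F_p).$$
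The space $E(p)$ is equivariantly equivalent to a free complex of dimension $(p-1)(n-1)$ [BZ]. So these groups vanish for $i\le n-2$.

Since $k\ge3$, we have $j+1\le n-2$. The section is therefore homotopic to the zero section, and $\Psi\alpha$ is null-homotopic. By Lemma 4.1, $c(\alpha)\equiv0\pmod p$. ∎

## 5. Rational non-vanishing

**Proposition 5.1.** *Suppose $k\equiv2n+1\pmod4$. There is a class in $\pi_j$ of the automorphism space of $E^{\mathbb Q}$ over $K$ whose image in every $\pi_jG_r^{\mathbb Q}$, $r\ge k$, has $c\ne0$.*

*Proof.* The cooperad $H^*(K;\mathbb Q)$, with zero differential, is a Sullivan model of $K$. Let $\mathrm{Gra}$ be its dual, shifted as in §3.2. We use three known facts; see [Wi, §3 and the appendix on twisting], [DW] and [FW2, §5].

1. For $k\equiv2n+1\pmod 4$, there is a nonzero cocycle $\gamma\in\operatorname{Der}^{k-2}(L_\infty,\mathsf G_1)$ sending $\ell_k$ to the signed sum of the labelled $k$-gons. Its image in $\operatorname{Der}(L_\infty,\mathrm{Cyc})$ is thus a nonzero multiple of $\delta$.

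2. Let $\Omega$ be a commutative dg algebra and $\zeta\colon L_\infty\to\mathrm{Gra}\hat\otimes\Omega$ an operad map. Operadic twisting gives a natural factorisation of $\zeta$ as
$$L_\infty\to\mathrm{Tw}_\zeta\to\mathrm{Gra}\hat\otimes\Omega.$$
The operad $\mathrm{Tw}_\zeta$ consists of series of graphs with labelled external and unlabelled internal vertices. The first map makes some vertices of the graphs in $\zeta$ internal. The second kills graphs with internal vertices. The twisted differential inserts $\zeta$ at internal vertices, and takes the commutator with the unary operation obtained from $\zeta$ by leaving one vertex external.

3. For $\zeta=\mu$, the single edge, there is a suboperad $\mathrm{Graphs}^2_n$. It consists of graphs whose internal vertices are at least bivalent and whose components all contain an external vertex. Its unshifted predual $\mathcal A$ is a cooperad in commutative dg algebras, with product given by gluing external vertices. It maps quasi-isomorphically to $H^*(E;\mathbb Q)$. By rational formality [FW1], it is a model of $E^{\mathbb Q}$, including the nullary operation.

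Let $B$ be a triangulated $(j+1)$-sphere, and let $\beta$ be a polynomial $(j+1)$-form on $B$ with integral $1$. For a $q$-simplex $\sigma$ of $B$, put $\Omega_\sigma=\Omega^*(\Delta^q)$ and
$$\zeta_\sigma=\mu+\sigma^*\beta\cdot\gamma.$$
This defines an operad map, since $\gamma$ is a cocycle, $d\beta=0$ and $\beta^2=0$.

A polygon is connected and has only bivalent vertices. So the graphs in (3) still span a dg suboperad $\mathcal O_\sigma\subset\mathrm{Tw}_{\zeta_\sigma}$, and $\zeta_\sigma$ factors as
$$L_\infty\to\mathcal O_\sigma\to\mathrm{Gra}\hat\otimes\Omega_\sigma.\tag{5.1}$$
Its $\Omega_\sigma$-linear predual is $\mathcal A_\sigma=(\mathcal A\otimes\Omega_\sigma,\ d+\sigma^*\beta\cdot d_\gamma)$. Here $d_\gamma\Gamma$ is a signed sum of two kinds of terms:

- quotients $\Gamma/\Delta$, where the full subgraph $\Delta$ is a $k$-gon with at most one external vertex;
- full subgraphs $\Delta$ containing all external vertices such that $\Gamma/\Delta$ is a $k$-gon.

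A polygon stays connected after removing a vertex. So in a product $\Gamma_1\Gamma_2$, each such polygon lies in one factor. Thus $d_\gamma$ is a derivation of the product. It vanishes on graphs without internal vertices. Hence $\mathcal A_\sigma$ is a cooperad in commutative dg $\Omega_\sigma$-algebras under $H^*(K;\mathbb Q)\otimes\Omega_\sigma$.

The number of edges minus the number of internal vertices is non-negative. It is preserved by $d$ and lowered by $d_\gamma$. Filtering by this number shows that restriction from a simplex to any vertex is a quasi-isomorphism $\mathcal A_\sigma\to\mathcal A$.

Sullivan's equivalence for simply connected rational spaces of finite type turns tensor products into products. It therefore turns the family $(\mathcal A_\sigma)$ into a family of operads over $K$, parametrised by $B$, with fibre $E^{\mathbb Q}$. Let $\alpha$ be its class.

The shifted chain operads of this family are the duals $\mathcal O_\sigma$. The first map in (5.1) is the standard map at a vertex, and $\operatorname{Map}(\mathrm{Lie},\mathcal CE^{\mathbb Q})$ is discrete. So (5.1) represents (3.1). Consequently $\Phi\alpha$ is the simplicial map $\sigma\mapsto\mu+\sigma^*\beta\cdot\gamma$, and
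$$\Phi_*\alpha=\pm\Big(\int_B\beta\Big)[\gamma]=\pm[\gamma].$$
By (1), $c(\alpha)\ne0$. ∎

## 6. Proofs of Theorem A and its corollaries

### Failure of the Mittag-Leffler condition

Suppose $0\le j\le n-3$ and $n+j\equiv3\pmod4$. Then $k=n-j$ satisfies $3\le k\le n$ and $k\equiv2n+1\pmod4$. Put $\Gamma_r=\pi_jA_r$ if $j\ge1$, and $\Gamma_r=U_r$ if $j=0$. Define $\Gamma_r^{\mathbb Q}$ likewise.

The space $G_r^{\mathbb Q}$ is a fibre of $A_r^{\mathbb Q}\to\operatorname{Map}^{\Sigma_2}(S^{n-1},K(\mathbb Q,n-1))$. The target has $\pi_0=\mathbb Q$ and $\pi_i=0$ for $1\le i\le n-2$. Hence $\pi_jG_r^{\mathbb Q}=\Gamma_r^{\mathbb Q}$, and we obtain compatible homomorphisms $c\colon\Gamma_r\to\mathbb Q$ for $r\ge k$. Proposition 5.1 and Lemma 2.1 give
$$c(\Gamma_r)\ne0\quad\text{for every }r\ge k.\tag{6.1}$$

Next, $A_2$ consists of the sections of degree $\pm1$ of an $S^{n-1}$-bundle over $\mathbb{RP}^{n-1}$. For $j\le n-3$, the twisted cohomology groups $H^s(\mathbb{RP}^{n-1};\pi_{j+s}S^{n-1})$ are finite, except for $(j,s)=(0,n-1)$, which measures the degree. So $\pi_jA_2$ is finite, say of order $N$. The $N$-th power of any element of $\Gamma_r$ lifts to $\pi_jG_r$. Proposition 4.2 gives
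$$N\,c(\Gamma_r)\subset\Big(\prod_{k<p\le r}p\Big)\mathbb Z[1/k!].\tag{6.2}$$

By (6.1) and (6.2), the groups $c(\Gamma_r)$ form a descending chain of nonzero subgroups of $\mathbb Q$ with zero intersection. This chain never stabilises, so $(\Gamma_r)$ is not Mittag-Leffler.

Moreover, $\lim^1\Gamma_r$ surjects onto
$${\lim}^1c(\Gamma_r)=\operatorname{coker}\Big(c(\Gamma_k)\to\lim_r c(\Gamma_k)/c(\Gamma_r)\Big).$$
The limit on the right is taken along surjections of countable groups, infinitely many of which are not injective. So the cokernel has cardinality $2^{\aleph_0}$. As the $\Gamma_r$ are countable, $\lim^1\Gamma_r$ has exactly this cardinality.

For $j=0$, a reflection splits $\pi_0A_r\to\{\pm1\}$ compatibly in $r$. Thus $\lim^1\pi_0A_r$ is the quotient of $\lim^1U_r$ by an action of $\{\pm1\}$, and has the same cardinality.

Finally, $c$ is nonzero on the group $\mathbb Q$ in (1.1), hence injective there. By (6.2), it vanishes on every class coming from $\operatorname{Aut}(E)$.

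### The remaining degrees

By Lemma 2.1, the groups $\Gamma_r^{\mathbb Q}$ are unipotent for every $j\geq 0$. A descending chain of unipotent subgroups stabilises, by rank. So these towers are Mittag-Leffler.

Suppose the group in (1.1) is zero. It surjects onto $\lim\Gamma_r^{\mathbb Q}$, so $\Gamma_s^{\mathbb Q}\to\Gamma_r^{\mathbb Q}$ is trivial for $s\gg r$. By Lemma 2.1, the image of $\pi_jA_s\to\pi_jA_r$ is then finite. These images therefore stabilise.

The only other case is $n$ even and $j=n-1$. For $s\gg r$, the image of $\pi_jA_s\to\pi_jA_r$ has rank at most one. It contains the image of $\pi_{n-1}SO(n)$, which is infinite, as is seen by evaluating at a point of $E(2)\simeq S^{n-1}$. This fixed subgroup has finite index in the images, so they stabilise. This proves Theorem A. ∎

### The corollaries

Corollary B follows from (2.1) and Theorem A with $j=i+1$. The count in Corollary C follows from (2.1) and Theorem A with $j=0$, since a Mittag-Leffler tower has trivial $\lim^1$.

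The tower $\pi_0A_r^{\mathbb Q}$ is an extension of the constant tower $\mathbb Q^\times$ by the Mittag-Leffler tower $U_r^{\mathbb Q}$. Its $\lim^1$ is therefore trivial, so every operad in Corollary C is rationally equivalent to $E$. ∎

## 7. Rigidity in positive characteristic

Now let $n\ge1$. We recall the framework of [Ho2, §§4 and 6]. Infinitesimal $E_n$-bimodules are functors on a category $\mathbf{Ib}$ with objects $\langle s\rangle$, $s\ge0$. The twisted arrow $\infty$-category $\mathrm{Tw}(E_n)\to\mathbf{Ib}$ is the left fibration classified by $E_n$. Its objects are the operations of $E_n$.

For a functor $\mathcal F\colon\mathrm{Tw}(E_n)\to\mathrm{Sp}$, and $\mu_0$ the nullary operation, we have
$$\mathrm{HH}^i(E_n;\mathcal F)=\pi_{-i}\lim\mathcal F,\qquad \mathrm{HQ}^i(E_n;\mathcal F)=\pi_{-i-n-1}\operatorname{fib}\big(\lim\mathcal F\to\mathcal F(\mu_0)\big).\tag{7.1}$$
The second formula is Hoang's Quillen principle ([Ho1]; [Ho2, §6.3]).

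**Lemma 7.1.** *The $\infty$-category $\mathrm{Tw}(E_n)^{\mathrm{op}}$ is sifted.*

*Proof.* We adapt Lurie's argument for categories of discs [Lu1, §5.5.2]. Let $\mathcal U$ be the poset of open sets
$$W=(\mathbb R^n\setminus\overline D)\sqcup D_1\sqcup\dots\sqcup D_s,$$
where $D$ is a round open disc and the $D_i\subset D$ are disjoint round open discs. Rescaling $D$ gives an operation $x_W\in E_n(s)$. An inclusion $W'\subset W$ gives a morphism $x_W\to x_{W'}$. This defines a functor $\mathcal U\to\mathrm{Tw}(E_n)^{\mathrm{op}}$.

By the definition of $\mathbf{Ib}$, the space $\operatorname{Map}_{\mathbf{Ib}}(\langle s\rangle,\langle t\rangle)$ consists of a disc $D'\supset D$ together with $t$ disjoint discs in $D'\cap W$. Taking centres identifies it with $\operatorname{Conf}_t(W)$ up to weak equivalence. So for $y\in E_n(t)$, naturally in $W$,
$$\operatorname{Map}_{\mathrm{Tw}(E_n)}(x_W,y)\simeq\operatorname{hofib}_y\big(\operatorname{Conf}_t(W)\to\operatorname{Conf}_t(\mathbb R^n)\big).$$

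The sets $W\in\mathcal U$ containing a given finite set form a cofiltered, hence weakly contractible, poset. The Seifert–van Kampen theorem [Lu1, Theorem A.3.1] therefore gives
$$\operatorname*{hocolim}_{W}\ \operatorname{Conf}_t(W)\times\operatorname{Conf}_{t'}(W)\simeq\operatorname{Conf}_t(\mathbb R^n)\times\operatorname{Conf}_{t'}(\mathbb R^n).$$
Taking homotopy fibres shows that $\operatorname{hocolim}_W\operatorname{Map}(x_W,y)\times\operatorname{Map}(x_W,y')$ is contractible for all $y,y'$. The case $t'=0$ says that $\mathcal U\to\mathrm{Tw}(E_n)^{\mathrm{op}}$ is cofinal. The general case then says that the diagonal of $\mathrm{Tw}(E_n)^{\mathrm{op}}$ is cofinal. ∎

*Proof of Theorem D.* Write $|y|$ for the arity of $y$, and put $\mathcal F(y)=C_*(Q(|y|);\mathbb F)$. By the finiteness assumption,
$$\lim\mathcal F\simeq\operatorname{Hom}_{\mathbb F_p}(\mathcal B,\mathbb F),\qquad \mathcal B=\operatorname*{colim}_{y\in\mathrm{Tw}(E_n)^{\mathrm{op}}}C^*(Q(|y|);\mathbb F_p).$$
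By Lemma 7.1, $\mathcal B$ is also the colimit in $E_\infty$-algebras.

We now use a standard feature of $p$-profinite homotopy theory [Lu2]. By the Eilenberg–Moore theorem [Dw], mod $p$ cochains send finite limits of $p$-finite spaces to finite colimits of $E_\infty$-algebras. Continuous cochains therefore send all small limits of $p$-profinite spaces to colimits. A space has the same mod $p$ cochains as its $p$-profinite completion. Hence
$$\mathcal B\simeq C^*(Z;\mathbb F_p),\qquad Z=\lim_{y}Q(|y|)^\wedge_p,$$
where the limit is taken in $p$-profinite spaces.

In particular, $\mathcal B$ has no cohomology in negative degrees, so $\lim\mathcal F$ is connective. This proves the vanishing of $\mathrm{HH}^i$.

The map $E_n\to Q$ gives a map from the constant functor $\mathbb F$ to $\mathcal F$, which is an equivalence at $\mu_0$. So $\lim\mathcal F\to\mathcal F(\mu_0)\simeq\mathbb F$ has a section, and its fibre is connective. By (7.1), $\mathrm{HQ}^i=0$ for $i\ge-n$.

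For the two consequences, let $O$ be the given operad. Write the Artinian ring as a finite tower of square-zero extensions of $\mathbb F$, or the sphere spectrum as the limit of its Postnikov tower over $\mathbb Z$. Each step $R'\to R''$ is a square-zero extension by some $N[d]$ with $d\ge0$, where $N$ is $\mathbb F$ or a finite abelian group.

The given equivalence provides an operad map from $E_n$ at the bottom of the tower. The obstruction to lifting $E_n\to\Omega^\infty(R''\otimes O)$ to $\Omega^\infty(R'\otimes O)$ lies in the fixed-colour Quillen cohomology of degree $d+1$, with coefficients in $C_*(E_n;N)$. In positive degrees this agrees with $\mathrm{HQ}$, since the fibre of the comparison map is the coefficient spectrum at the identity operation, namely $N$ [Ho1, §5].

The obstruction group vanishes by the first part, after filtering $N$ by groups of prime order if necessary. Lifting through the tower gives a map to $O$ from the linearisation of $E_n$. It becomes an equivalence after base change to $\mathbb F$, respectively $\mathbb Z$. It is therefore an equivalence, by nilpotence of the maximal ideal, respectively by the Hurewicz theorem. ∎
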